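# Two-phase stress-free joints and geometric rigidity for incompatible wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when two elastic materials with different prestrains can be combined without residual stress. If their energy wells $\mathrm{SO}(d)A_0$ and $\mathrm{SO}(d)A_1$ are rank-one connected, a laminate is stress-free. We prove that otherwise no microstructure is stress-free, even approximately: in every dimension, the union of the two wells satisfies the geometric rigidity estimate of Friesecke, James and Müller. This proves Kinderlehrer's conjecture on the two-well problem, which in three dimensions was known only under restrictions on $A_1A_0^{-1}$.

As a consequence, the homogenized stored energy of such a composite has a positive lower bound that does not depend on the geometry. In three dimensions we find its sharp size. Let $\lambda_1\le\lambda_2\le\lambda_3$ be the singular values of $A_1A_0^{-1}$, with $\lambda_1<1<\lambda_3$ bounded away from $1$. Then the least residual energy at volume fraction $\theta$ is comparable to $|\lambda_2-1|^2\theta(1-\theta)$.

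**Keywords:** nonlinear elasticity, prestrain, stress-free joint, homogenization, two-well problem, geometric rigidity estimate, unique continuation.

**MSC-2020:** 49J45; 74B20; 74N15; 74Q20; 35B27.

## 1 Introduction

The components of a composite usually have different natural shapes, so that bonding them creates residual stress. The exceptions are the stress-free joints of Ericksen [Eri83] and James [Jam86]. Neukamm and Richter [NR24] showed that homogenization and linearization commute for periodic composites whose prestrain is a perturbation of order $h$ of such a joint. The residual energy is then of order at most $h^2$. Their joints may have arbitrary measurable geometry. This raises the question of which materials can form one.

In this paper we answer the question for two materials. If the prestrains are $A_0$ and $A_1$, a stress-free deformation solves

$$
Du\in K:=\mathrm{SO}(d)A_0\cup \mathrm{SO}(d)A_1 . \tag{1.1}
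$$

Across a smooth interface, Hadamard's jump condition requires a rank-one connection between the wells. For rough or increasingly fine geometries this argument fails, and for general sets of matrices so does its conclusion. Four matrices without rank-one connections can support non-trivial approximate solutions, and five can support exact ones, see [Mül99, Kir03]. A conjecture attributed to Kinderlehrer [Kin88] asserts that this cannot happen for two wells, see [Mül99, DKMS00, BJ15].

Our main result, Theorem 3.1, proves the conjecture in its optimal quantitative form. If the wells are not rank-one connected, then

$$
\min_{F\in K}\|Du-F\|_{L^p(\Omega)}\le C\,\|\operatorname{dist}(Du,K)\|_{L^p(\Omega)},\qquad 1<p<\infty .
$$

It follows that homogenization lowers the energy of such a composite by at most a bounded factor (Theorem 3.3).

We then study nearly compatible wells in three dimensions, where compatibility means $\lambda_2=1$. Theorem 3.4 gives the sharp dependence of the residual energy on $|\lambda_2-1|$. At the level of the materials, it is a converse to the hypothesis of [NR24]: for a fixed volume fraction, a residual energy of order $h^2$ forces $|\lambda_2-1|\le Ch$, whatever the microstructure.

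**Key tools for the proofs and survey of the literature.** For one well the estimate is due to Friesecke, James and Müller [FJM02]. For other submanifolds of matrices see [Bor26]. Šverák [Šve93] solved the two-well problem in the plane, and Matos [Mat92] treated strongly incompatible wells. Dolzmann, Kirchheim, Müller and Šverák [DKMS00] proved the conjecture for $d=3$ when $A_1A_0^{-1}$ lies in a large explicit neighbourhood of the identity. They also showed that the rank-one convex hull of $K$ is always trivial, while the polyconvex hull need not be. Thus the relations between minors do not suffice. To our knowledge the remaining cases were open.

Chaudhuri and Müller [CM04] proved the linear estimate for strongly incompatible wells. De Lellis and Székelyhidi [DS06] derived it from qualitative rigidity by a covering argument, which we follow in Section 5.3. Theorem 3.4 is a finite-strain counterpart, up to constants, of Kohn's formula for two geometrically linear wells [Koh91]. The role of $\lambda_2$ in hysteresis is discussed in [ZJM09].

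Our proof treats (1.1) as a free boundary problem. After a normalization, one well is $\mathrm{SO}(d)$ and the other strictly contracts a plane $V$. There are three steps.

1. A $2\times2$ minor on $V$ bounds the local fraction of the second phase. Inequalities of this kind go back to [Šve93, DKMS00]. We combine it with [FJM02] in a De Giorgi iteration: where the second phase is sparse, it is absent.
2. A region free of the second phase has no boundary. We touch the boundary with a ball and blow up to a half-space. Its boundary contains a direction of $V$, and along nearby directions the map is 1-Lipschitz. This excludes the second phase on the other side.
3. A mixture of the phases has, at some place and scale, a small but positive fraction of the second phase. This contradicts the first two steps.

For Theorem 3.4 we run the same scheme on boxes of aspect ratio $|\lambda_2-1|^{-1/2}$.

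### 1.1 Notation

- $|F|$ is the Frobenius norm, $\operatorname{sym}F$ the symmetric part, and $F'$ the upper left $2\times2$ block of $F$.
- $(f)_U$ is the mean of $f$ over $U$, and $\langle f\rangle$ is the mean of a periodic function.
- A bounded domain $\Omega$ is a *John domain* if there are $x_0\in\Omega$ and $J\ge1$ with the following property. Every point is joined to $x_0$ by a curve $c$, parametrized by arclength from that point, with $\operatorname{dist}(c(t),\partial\Omega)\ge t/J$. Lipschitz domains and their bi-Lipschitz images are John domains.

The standard estimates (A1)–(A5) that we use are stated in Appendix A.

## 2 Modeling of two-phase prestrained composites

Let $d\ge2$. Fix $A_0,A_1\in\mathbb R^{d\times d}$ with $\det A_i>0$ and $|A_i|,|A_i^{-1}|\le L$. We assume that the wells $K_i:=\mathrm{SO}(d)A_i$ are distinct, and set $K:=K_0\cup K_1$.

**Definition 2.1 (Compatibility and stress-free joints).** The wells are *compatible* if $F_1-F_0$ has rank one for some $F_i\in K_i$. A *two-phase stress-free joint* is a Lipschitz map $u$ on a Lipschitz domain such that $Du\in K$ a.e. and each well is attained on a set of positive measure.

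Let $\lambda_1\le\dots\le\lambda_d$ be the singular values of $A_1A_0^{-1}$, and put

$$
\Delta:=\max\{1-\lambda_2,\ \lambda_{d-1}-1,\ 0\}.
$$

For $d=3$ this is $|\lambda_2-1|$.

**Remark 2.2 (Normalization).** A linear change of the independent variable reduces to $A_0=I$ and $A_1=H:=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$. Exchanging the wells replaces the $\lambda_i$ by their reciprocals. Hence, if $\Delta>0$, we may assume $\lambda_2<1$, with $1-\lambda_2$ comparable to $\Delta$. These changes affect all estimates below only through constants depending on $d$, $p$ and $L$.

**Remark 2.3 (Criterion of [BJ87]).** The wells are compatible if and only if $\Delta=0$. Indeed, if $RH-I$ has rank one, then $H$ is isometric on a hyperplane. So $H$ cannot strictly contract or strictly expand a plane. The converse is shown in Section 4.

**Assumption 2.4 (Periodic composite).** Let $Y$ be the period cell of some lattice. Let $\chi:\mathbb R^d\to\{0,1\}$ be measurable and $Y$-periodic, with mean $\theta$, and set $A(y):=A_{\chi(y)}$. The stored energy function $W(y,F)$ is Borel, $Y$-periodic in $y$, and satisfies

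$$
W(y,F)\ge\alpha\operatorname{dist}^2(F,\mathrm{SO}(d))\qquad\text{for some }\alpha>0 .
$$

As in [Mül87, NR24], the homogenized stored energy function is

$$
W_{\rm hom}(F):=\inf_{k\in\mathbb N}\ \inf_{\varphi\in W^{1,\infty}_{\rm per}(kY,\mathbb R^d)}\ \frac1{|kY|}\int_{kY}W\big(y,(F+D\varphi)A(y)^{-1}\big)\,dy .
$$

We call $\inf W_{\rm hom}$ the *residual energy*.

## 3 Main results

### 3.1 Geometric rigidity estimate for two wells

**Theorem 3.1 (Two-well rigidity).** *Assume $\Delta>0$. Let $\Omega$ be a John domain and $1<p<\infty$. For every $u\in W^{1,p}(\Omega,\mathbb R^d)$ there is $F\in K$ with*

$$
\|Du-F\|_{L^p(\Omega)}\le C\,\|\operatorname{dist}(Du,K)\|_{L^p(\Omega)} . \tag{3.1}
$$

*The constant depends only on $d$, $p$, $L$, $J$ and a positive lower bound for $\Delta$.* (For the proof see Section 5.3.)

**Corollary 3.2 (Kinderlehrer's conjecture).** *A two-phase stress-free joint exists if and only if the wells are compatible. If they are not, then every $W^{1,\infty}$-gradient Young measure on a Lipschitz domain with support in $K$ is a constant Dirac mass. In particular, $K$ equals its quasiconvex hull.* (For the proof see Section 5.3.)

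### 3.2 Lower bounds for the homogenized stored energy function

**Theorem 3.3 (Residual energy).** *Assume $\Delta>0$ and Assumption 2.4. Then for all $F\in\mathbb R^{d\times d}$,*

$$
W_{\rm hom}(F)\ge c\,\alpha\,\big[(1-\theta)\operatorname{dist}^2(F,K_0)+\theta\operatorname{dist}^2(F,K_1)\big]\ge c\,\alpha\operatorname{dist}^2(K_0,K_1)\,\theta(1-\theta).
$$

*The constant $c>0$ depends only on $d$, $L$ and a positive lower bound for $\Delta$.* (For the proof see Section 5.3.)

If also $W\le\beta\operatorname{dist}^2(\cdot,\mathrm{SO}(d))$, the choice $\varphi=0$ gives an upper bound of the same form as the middle expression. So $W_{\rm hom}$ is determined up to constants by the volume fraction alone.

**Theorem 3.4 (Sharp dependence on the incompatibility).** *Let $d=3$, $\lambda_1\le1-1/L$ and $\lambda_3\ge1+1/L$. There is $c=c(L)>0$ such that every composite as in Assumption 2.4 satisfies*

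$$
\inf W_{\rm hom}\ge c\,\alpha\,|\lambda_2-1|^2\,\theta(1-\theta). \tag{3.2}
$$

*Conversely, for every $\theta$ there is a laminate such that $\inf W_{\rm hom}\le C(L)\,\beta\,|\lambda_2-1|^2\theta(1-\theta)$ whenever $W\le\beta\operatorname{dist}^2(\cdot,\mathrm{SO}(3))$.* (For the proof see Sections 4 and 5.4.)

We do not determine the sharp rate when two singular values tend to $1$ simultaneously, or when $d>3$.

### 3.3 Separation of rotations from contractions

Theorem 3.1 follows from a statement in which the second phase need not be a well. Given a two-dimensional subspace $V\subset\mathbb R^d$ and $\gamma\in(0,1)$, set

$$
\mathcal K:=\{F\in\mathbb R^{d\times d}:\ |F|\le L,\ \ |Fe|\le(1-\gamma)|e|\text{ for all }e\in V\}.
$$

For a map $u$ and a measurable function $\chi$ with values in $\{0,1\}$, write

$$
Z:=(1-\chi)\operatorname{dist}(Du,\mathrm{SO}(d))+\chi\operatorname{dist}(Du,\mathcal K). \tag{3.3}
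$$

**Theorem 3.5 (Separation of phases).** *Let $\Omega$ be a John domain and $1\le p<\infty$. For all $u\in W^{1,p}(\Omega,\mathbb R^d)$ and all $\chi$,*

$$
\min\big\{|\{\chi=0\}|,\ |\{\chi=1\}|\big\}\le C\int_\Omega Z^p\,dx,\qquad C=C(d,p,L,\gamma,J).
$$

(For the proof see Section 5.3.)

**Corollary 3.6 (Several wells).** *Let $A_1,\dots,A_N$ have positive determinant. Suppose that for each $i<N$ there is a plane $V_i$ with $|A_je|<|A_ie|$ for all $j>i$ and $e\in V_i\setminus\{0\}$. Then (3.1) holds for $K=\bigcup_i\mathrm{SO}(d)A_i$, with a constant depending also on the $A_i$.* (For the proof see Section 5.3.)

## 4 Example: Laminates

Let $A_0=I$ and $A_1=H$. Suppose first that $\Delta=0$, so that $H=\operatorname{diag}(\lambda_1,1,\dots,1,\lambda_d)$ with $\lambda_1\le1\le\lambda_d$. There is a unit vector $e\in\operatorname{span}(e_1,e_d)$ with $|He|=1$. Let $R$ be the rotation of this plane with $RHe=e$. Then $RH-I$ vanishes on $e,e_2,\dots,e_{d-1}$, so that $RH-I=a\otimes\nu$ with $|\nu|=1$.

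Let $\chi(x)=\chi_0(x\cdot\nu)$, where $\chi_0$ is $1$-periodic with mean $\theta\in(0,1)$. Then $I+\chi\,a\otimes\nu$ is the gradient of a two-phase stress-free joint. It is periodic with respect to a unit cube that has a face normal to $\nu$.

Now let $d=3$ and $\lambda_1<1<\lambda_3$, with $\lambda_2$ arbitrary. Take $R$, $a$ and $\nu$ as above for $\operatorname{diag}(\lambda_1,1,\lambda_3)$. Since $R$ fixes $e_2$,

$$
R\operatorname{diag}(\lambda_1,1,\lambda_3)-I=a\otimes\nu=RH-\operatorname{diag}(1,\lambda_2,1).
$$

Thus $I+\chi\,a\otimes\nu$ and $\operatorname{diag}(1,\lambda_2,1)+\chi\,a\otimes\nu$ are both periodic gradients. The first is stress-free in phase $0$, and the second is stress-free in phase $1$. In the other phase, each is within $|\lambda_2-1|$ of the well. The better of the two has energy at most $C\beta|\lambda_2-1|^2\min\{\theta,1-\theta\}$. This proves the upper bound in Theorem 3.4.

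## 5 Proofs

### 5.1 Limits of almost stress-free deformations

In Sections 5.1 and 5.2 we choose coordinates with $V=\operatorname{span}(e_1,e_2)$. We set $q:=2d/(d+1)\in(1,2)$. Its Sobolev exponent equals its dual exponent $q'=2d/(d-1)$.

A unit vector $e$ is called *admissible* if $\operatorname{dist}(e,V)\le\gamma/(2L)$. In that case $|Fe|\le1-\gamma/2$ for all $F\in\mathcal K$.

**Definition 5.1.** Let $O$ be open. A *relaxed state* on $O$ is a pair $(u,\omega)$, where $u$ is locally Lipschitz with bounded gradient and $\omega:O\to[0,1]$ is measurable, such that:

- **(R1)** $|Du\,e|\le1-\frac\gamma2\omega$ a.e., for every admissible $e$;
- **(R2)** $\det(I-R^TDu)'\ge\gamma^2\omega$ a.e., for every $R\in\mathrm{SO}(d)$;
- **(R3)** for every ball $B\subset O$ there is $R\in\mathrm{SO}(d)$ with $\int_B|Du-R|^q\le C_0\int_B\omega$.

Here $C_0=C_0(d,L)$ is the constant fixed in the next proof.

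Relaxed states are invariant under rigid motions of the target and under the rescaling $(u,\omega)\mapsto(r^{-1}u(z+r\,\cdot),\omega(z+r\,\cdot))$. They are also closed under weak-$*$ convergence of $(Du,\omega)$. Indeed, (R1) and (R3) pass to the limit by convexity and the compactness of $\mathrm{SO}(d)$, and (R2) by the weak continuity of minors.

**Lemma 5.2.** *Let $O$ be a cube or a ball. Let $u_k\in W^{1,1}(O,\mathbb R^d)$ and $\chi_k$ satisfy $Z_k\to0$ in $L^1(O)$, with $Z_k$ as in (3.3). Then, along a subsequence, $\chi_k\overset*\rightharpoonup\omega$, and $(u,\omega)$ is a relaxed state for some $u$.*

*Proof.* Where $|Du_k|>2(L+\sqrt d)$ we have $|Du_k|\le2Z_k$. By the truncation (A2), we may therefore assume that the $u_k$ are uniformly Lipschitz, keeping $\chi_k$ unchanged. Then $Z_k\to0$ in $L^q$. Along a subsequence, $Du_k\overset*\rightharpoonup Du$ and $\chi_k\overset*\rightharpoonup\omega$.

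For admissible $e$ we have $|Du_k\,e|\le1-\frac\gamma2\chi_k+Z_k$. This gives (R1).

Let $F\in\mathrm{SO}(d)$ if $\chi=0$, and $F\in\mathcal K$ if $\chi=1$. For every unit vector $e\in V$,

$$
e\cdot(I-R^TF)e\ge1-|Fe|\ge\gamma\chi .
$$

Every $2\times2$ matrix $M$ satisfies $\det M\ge\det\operatorname{sym}M$. Hence $\det(I-R^TF)'\ge\gamma^2\chi$, and so

$$
\det(I-R^TDu_k)'\ge\gamma^2\chi_k-CZ_k .
$$

The weak continuity of minors gives (R2).

Finally, $\operatorname{dist}(Du_k,\mathrm{SO}(d))\le Z_k+(L+\sqrt d)\chi_k$. Applying (A1) with exponent $q$ and passing to the limit gives (R3). ∎

### 5.2 Unique continuation for relaxed states

**Lemma 5.3 (A sparse phase is absent).** *There is $\delta=\delta(d,L,\gamma)\in(0,1)$ with the following property. If $(u,\omega)$ is a relaxed state on $B_r(z)$ and $(\omega)_{B_r(z)}\le\delta$, then $\omega=0$ a.e. in $B_{r/2}(z)$.*

*Proof.* We may take $z=0$ and $r=1$. Put $\phi(\rho):=\int_{B_\rho}\omega$, and let $\frac12\le\rho'<\rho\le1$.

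Take $R$ from (R3) for $B_\rho$. Let $w:=x-R^Tu-c$ have mean zero on $B_\rho$. By (R3) and the Sobolev–Poincaré inequality,

$$
\|w\|_{L^{q'}(B_\rho)}+\|Dw\|_{L^q(B_\rho)}\le C\phi(\rho)^{1/q}.
$$

Let $\xi\in C_c^\infty(B_\rho;[0,1])$ equal $1$ on $B_{\rho'}$, with $|\nabla\xi|\le C/(\rho-\rho')$. By (R2) and an integration by parts,

$$
\gamma^2\phi(\rho')\le\int\xi\det(Dw)'=\int w_1(\partial_2\xi\,\partial_1w_2-\partial_1\xi\,\partial_2w_2)\le\frac{C}{\rho-\rho'}\,\phi(\rho)^{1+1/d}.
$$

For $\phi_j:=\phi(\frac12+2^{-j-1})$ this reads $\phi_{j+1}\le C2^j\phi_j^{1+1/d}$. If $\phi_0$ is small enough, induction gives $\phi_j\le2^{-dj}\phi_0$. Hence $\phi(\frac12)=0$. ∎

**Lemma 5.4 (Half-spaces).** *Let $(u,\omega)$ be a relaxed state on $\mathbb R^d$ with $u(x)=x$ on a half-space $\{x\cdot\nu<0\}$. Then $\omega=0$ a.e.*

*Proof.* Set $w:=u-x$. Let $e$ be admissible with $e\cdot\nu>0$. By (R1) we have $e\cdot Dw\,e\le0$ a.e. Since $w$ is Lipschitz, the function $t\mapsto e\cdot w(x+te)$ is non-increasing for every $x$. It vanishes for very negative $t$. Therefore $e\cdot w\le0$ everywhere.

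Since $\dim V=2$, there is a unit vector $\tau\in V$ orthogonal to $\nu$. For small $s>0$, the normalizations of $\tau+s\nu$ and $-\tau+s\nu$ are admissible. Letting $s\to0$ gives $\tau\cdot w\equiv0$. Thus

$$
1=\tau\cdot Du\,\tau\le1-\tfrac\gamma2\omega\qquad\text{a.e.}\qquad ∎
$$

**Proposition 5.5 (Unique continuation).** *Let $(u,\omega)$ be a relaxed state on a connected open set $O$. If $(\omega)_B\le\delta$ for some ball $B\subset O$, then $\omega=0$ a.e. in $O$.*

*Proof.* Let $O_0$ be the largest open subset of $O$ on which $\omega=0$ a.e. It is non-empty by Lemma 5.3.

Suppose $O_0\ne O$. Then $O$ contains a point of $\partial O_0$. Take the largest ball $B'\subset O_0$ centred at a nearby point of $O_0$. Its boundary contains a point $z\in O\setminus O_0$.

By (R3), $u$ is a rigid motion on $B'$. We may assume that $z=0$ and that $u(x)=x$ on $B'$. Since $0\notin O_0$, Lemma 5.3 gives $(\omega)_{B_r}>\delta$ for all small $r$.

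The pairs $(r^{-1}u(r\,\cdot),\omega(r\,\cdot))$ converge, along a sequence $r\to0$, to a relaxed state $(\bar u,\bar\omega)$ on $\mathbb R^d$. The map $\bar u$ is the identity on a half-space, and $(\bar\omega)_{B_1}\ge\delta$. This contradicts Lemma 5.4. ∎

### 5.3 Separation of phases; proofs of Theorems 3.1, 3.3, 3.5 and Corollaries 3.2, 3.6

**Proposition 5.6 (Mixing costs energy).** *Let $\sigma:=2^{-d-1}$. There is $\eta=\eta(d,L,\gamma)>0$ such that for every cube $Q$, every $u\in W^{1,1}(Q,\mathbb R^d)$ and every $\chi$,*

$$
\sigma\le(\chi)_Q\le1-\sigma\quad\Longrightarrow\quad(Z)_Q\ge\eta .
$$

*Proof.* Suppose not. After scaling, there are $u_k$ and $\chi_k$ on the unit cube $Q$ with $(\chi_k)_Q\in[\sigma,1-\sigma]$ and $Z_k\to0$ in $L^1$. Lemma 5.2 gives a relaxed state $(u,\omega)$ with $(\omega)_Q\ge\sigma$. By Proposition 5.5,

$$
(\omega)_B>\delta\qquad\text{for every ball }B\subset Q. \tag{5.1}
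$$

Fix $\rho>0$ such that $Q':=\{x\in Q:\operatorname{dist}(x,\partial Q)\ge\rho\}$ has measure at least $1-\sigma/2$. Then $|Q'\cap\{\chi_k=0\}|\ge\sigma/2$. By the maximal inequality (A3), this set contains a density point $x_k$ of $\{\chi_k=0\}$ with

$$
\sup_{0<r\le\rho}(Z_k)_{B_r(x_k)}\le C\|Z_k\|_{L^1(Q)}\to0 .
$$

We may assume that $x_k$ converges. By (5.1), $(\chi_k)_{B_\rho(x_k)}>\delta$ for large $k$. On the other hand, $(\chi_k)_{B_r(x_k)}\to0$ as $r\to0$. So there is $r_k\in(0,\rho)$ with $(\chi_k)_{B_{r_k}(x_k)}=\delta$.

Rescale $B_{r_k}(x_k)$ to $B_1$ and apply Lemma 5.2 again. We obtain a relaxed state on $B_1$ whose density has mean exactly $\delta$. By Proposition 5.5 this density vanishes, a contradiction. ∎

*Proof of Theorem 3.5.* **Step 1 – Cubes.** Let $Q$ be a cube. Let $S$ be one of the two phases, chosen so that $|S\cap Q|\le|Q|/2$. Consider the maximal dyadic subcubes $P$ of $Q$ that have a child in which $S$ occupies more than half of the volume.

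These cubes are disjoint and cover $S\cap Q$ up to a null set. Each satisfies $\sigma|P|<|S\cap P|\le|P|/2$. The upper bound holds by maximality, or by the choice of $S$ if $P=Q$. Proposition 5.6 and Jensen's inequality give

$$
|S\cap Q|\le\sum_P|P|\le\eta^{-p}\int_QZ^p .
$$

**Step 2 – John domains.** By Step 1, every cube $Q\Subset\Omega$ has a constant $\chi_Q\in\{0,1\}$ with $\|\chi-\chi_Q\|_{L^p(Q)}\le\eta^{-1}\|Z\|_{L^p(Q)}$. Lemma A.1 gives the claim. ∎

*Proof of Theorem 3.1.* By Remark 2.2, we may assume $K_0=\mathrm{SO}(d)$ and $K_1=\mathrm{SO}(d)H\subset\mathcal K$. Here $V=\operatorname{span}(e_1,e_2)$, $\gamma=1-\lambda_2$, and $L$ is enlarged.

Let $\chi=1$ where $Du$ is closer to $K_1$ than to $K_0$, and $\chi=0$ elsewhere. Then $Z\le\operatorname{dist}(Du,K)$. Let $i$ be the phase of larger measure. We have

$$
\operatorname{dist}(Du,K_i)\le\operatorname{dist}(Du,K)+C\,\mathbf 1_{\{\chi\ne i\}} .
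$$

Theorem 3.5 therefore gives

$$
\|\operatorname{dist}(Du,K_i)\|_{L^p(\Omega)}\le C\|\operatorname{dist}(Du,K)\|_{L^p(\Omega)}. \tag{5.2}
$$

By Lemma A.1, the one-well estimate (A1) holds on John domains. We apply it to $u$ if $i=0$, and to $u\circ H^{-1}$ if $i=1$. This proves (3.1). ∎

*Proof of Corollary 3.2.* If the wells are compatible, Section 4 provides a joint. If they are not, (3.1) shows that every solution of (1.1) is affine.

A gradient Young measure with support in $K$ is generated by a bounded sequence $Du_k$ with $\operatorname{dist}(Du_k,K)\to0$ in $L^2$. By (3.1), a subsequence converges in $L^2$ to a constant matrix in $K$. The quasiconvex hull of $K$ consists of the barycentres of the homogeneous measures of this kind [Mül99], so it equals $K$. ∎

*Proof of Corollary 3.6.* Change variables so that $A_1=I$. All other wells then lie in a set of the form $\mathcal K$. As in (5.2), the distance of $Du$ either to the first well or to the union of the others is controlled in $L^p$. The claim follows by induction on $N$. ∎

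*Proof of Theorem 3.3.* Let $u=Fx+\varphi$ be a competitor, and put $z(y):=\operatorname{dist}(Du,K_{\chi(y)})$. Its energy is at least $c\alpha\langle z^2\rangle$.

Apply (3.1) on cubes whose side length tends to infinity. This gives $M\in K$ with $\langle|Du-M|^2\rangle\le C\langle z^2\rangle$. Since $\langle Du\rangle=F$, also $\langle|Du-F|^2\rangle\le C\langle z^2\rangle$.

The first inequality now follows from $\operatorname{dist}(F,K_\chi)\le z+|Du-F|$. The second follows from $(1-\theta)a^2+\theta b^2\ge\theta(1-\theta)(a+b)^2$. ∎

### 5.4 Nearly compatible wells; proof of Theorem 3.4

Let $d=3$ and $\Delta>0$. By Remark 2.2 we may assume

$$
A_0=I,\qquad A_1=H,\qquad\lambda_1\le1-\kappa,\qquad\lambda_2=1-\epsilon<1,\qquad\kappa\le\lambda_i\le1/\kappa,
$$

where $\kappa=\kappa(L)>0$. In this section, constants depend only on $L$ unless stated otherwise, and we write $Z:=\operatorname{dist}(Du,K_\chi)$. By the truncation (A2), it will suffice to consider maps with $|Du|\le C_L$.

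Let $F_0(x)=R_0(x)H^{\chi(x)}$ be a measurable choice of a point of $K_{\chi(x)}$ nearest to $Du(x)$. With $n:=R_0e_2$ we have

$$
F_0e_2=s\,n,\qquad(\operatorname{cof}F_0)e_2=t\,n,\qquad(s,t)=\begin{cases}(1,1)&\text{if }\chi=0,\\(1-\epsilon,\lambda_1\lambda_3)&\text{if }\chi=1.\end{cases} \tag{5.3}
$$

We use the boxes

$$
Q_r(x):=x+(-r,r)\times(-r/\sqrt\epsilon,\,r/\sqrt\epsilon)\times(-r,r).
$$

With $E:=\operatorname{diag}(1,\epsilon^{-1/2},1)$ and $R\in\mathrm{SO}(3)$, we define the excess by

$$
m_R:=\chi+|(Du-R)E|^2,\qquad\Phi(Q):=\min_{R\in\mathrm{SO}(3)}(m_R)_Q .
$$

**Proposition 5.7 (Gap for the excess).** *There is $\delta_*=\delta_*(L)\in(0,1)$ such that for every $\Lambda\ge1$ there is $\eta>0$ with the following property. Let $\epsilon\le\eta$ and $|Du|\le C_L$ on $\mathbb R^3$. Suppose that for some $x,b\in\mathbb R^3$ and all $r>0$,*

$$
(Z)_{Q_r(x)}\le\eta\epsilon,\qquad\big(|Du\,e_2-b|^2\big)_{Q_r(x)}\le\Lambda\epsilon . \tag{5.4}
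$$

*Then $\Phi(Q_r(x))\notin[\delta_*/2,\delta_*]$ for all $r>0$.*

We first deduce the theorem.

*Proof of (3.2).* Write $\Theta:=\theta(1-\theta)>0$. We must show $\langle Z^2\rangle\ge c\,\epsilon^2\Theta$ for every $u$ with periodic gradient.

We may assume $\langle Z^2\rangle\le1$, so that $\langle Du\rangle$ is bounded. Truncating the periodic part of $u$ by (A2) increases $\langle Z^2\rangle$ by at most a bounded factor. So we may assume $|Du|\le C_L$. We may then also assume $\langle Z^2\rangle\le\epsilon^2\Theta$, since otherwise there is nothing to prove.

**Step 1 – The second column of $Du$.** Let $f:=Du\,e_2$ and $g:=(\operatorname{cof}Du)e_2$. Then $f\cdot g=\det Du$. The mean of a minor of $Du$ is the corresponding minor of $\langle Du\rangle$. Therefore $\langle f\cdot g\rangle=\langle f\rangle\cdot\langle g\rangle$.

Denote values at a second point $\tilde x$ by a tilde. The identity says that $(f-\tilde f)\cdot(g-\tilde g)$ has mean zero in $(x,\tilde x)$. By (5.3),

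$$
(f-\tilde f)\cdot(g-\tilde g)=(s-\tilde s)(t-\tilde t)+\tfrac12(s\tilde t+\tilde st)|n-\tilde n|^2+\mathrm{err},
$$

where

$$
|\mathrm{err}|\le C(Z+\tilde Z)\big(|n-\tilde n|+|\chi-\tilde\chi|+Z+\tilde Z\big).
$$

The first term is at least $-C\epsilon|\chi-\tilde\chi|$, and $|\chi-\tilde\chi|$ has mean $2\Theta$. Averaging and using Young's inequality, we bound the mean of $|n-\tilde n|^2$ by

$$
C\big(\epsilon\Theta+\sqrt{\langle Z^2\rangle\Theta}+\langle Z^2\rangle\big)\le C\epsilon\Theta .
$$

With $b:=\langle f\rangle$, it follows that $\langle|Du\,e_2-b|^2\rangle\le C\epsilon\Theta$.

**Step 2 – Good points lie in one phase.** Call $x$ *good* if it satisfies (5.4) and is a Lebesgue point of $Du$, $\chi$ and $Z$. By (A3) and Step 1, the other points have volume fraction at most

$$
C\frac{\langle Z^2\rangle}{\eta^2\epsilon^2}+C\frac\Theta\Lambda . \tag{5.5}
$$

Fix $\Lambda$ so that the last term is at most $\Theta/2$. Let $\eta$ be given by Proposition 5.7; we are free to decrease it. If $\epsilon>\eta$, the claim follows from Theorem 3.3. So let $\epsilon\le\eta$.

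At a good point, $\Phi(Q_r(x))$ is continuous in $r$ and tends to $\min_Rm_R(x)$ as $r\to0$. This limit is at least $1$ if $\chi(x)=1$. If $\chi(x)=0$, it is at most $Z(x)^2/\epsilon\le\eta^2<\delta_*/2$.

By Proposition 5.7, $\Phi(Q_r(x))$ therefore stays above $\delta_*$ for all $r$ in the first case, and below $\delta_*/2$ in the second. But as $r\to\infty$ it tends to $\min_R\langle m_R\rangle$, which does not depend on $x$. Hence all good points lie in the same phase.

Consequently (5.5) is at least $\min\{\theta,1-\theta\}\ge\Theta$. This gives $\langle Z^2\rangle\ge c\,\epsilon^2\Theta$. ∎

*Proof of Proposition 5.7.* We use the variable $X:=(x_1,\sqrt\epsilon\,x_2,x_3)$, in which the boxes $Q_r$ are cubes. Integrals now refer to $X$, as do derivatives of the function $U$ below. The symbol $Du$ keeps its meaning.

For $R\in\mathrm{SO}(3)$ and $c\in\mathbb R^3$, put

$$
U:=E(R^Tu-x-c),\qquad G:=R^TDu-I,\qquad P:=GE,\qquad m:=m_R=\chi+|P|^2,\qquad\zeta:=Z/\epsilon .
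$$

Then $DU=EGE$. We write $v:=(U_1,U_3)$, and $D_\perp$ for the derivative in $(X_1,X_3)$.

**Step 1 – Pointwise inequalities.** We have $G+G^T+G^TG=\chi(H^2-I)+O(Z)$. Multiplying by $E$ on both sides gives

$$
2\operatorname{sym}DU+P^TP=\chi\Sigma+O(\zeta),\qquad\Sigma:=\operatorname{diag}(\lambda_1^2-1,\ \epsilon-2,\ \lambda_3^2-1). \tag{5.6}
$$

The $(j,2)$ entries of the first identity show that $|G_{2j}|\le C(|Ge_2|+Z)$ for $j=1,3$. Since $Z$ is bounded, we conclude

$$
|Dv|\le|P|,\qquad|D_\perp v|\le C,\qquad|\operatorname{sym}DU|+|D_\perp U|^2\le C(m+\zeta). \tag{5.7}
$$

Let $M_{12},M_{23},M_{13},M_{123}$ denote the principal minors with the indicated indices. We first evaluate them at $G_0:=R^TF_0-I$, and claim that

$$
\begin{aligned}
\tfrac\kappa4\,\epsilon\chi&\le M_{12},\\
|G_0e_2|^2&\le2(M_{12}+M_{23}+M_{123})+C\epsilon\chi,\\
|G_0|^2&\le2(M_{12}+M_{23}+M_{13})+C\chi .
\end{aligned}
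$$

The first inequality holds because $-2\operatorname{sym}G_0'\ge\chi\operatorname{diag}(\kappa,\epsilon)$.

For the second, put $F:=I+G_0$ and $n_2:=e_2\cdot R^Tn$. By (5.3),

$$
M_{12}+M_{23}+M_{123}=\det F-F_{22}-(\operatorname{cof}F)_{22}+1=(s-1)(t-1)+(s+t)(1-n_2),
$$

while $|G_0e_2|^2=(s-1)^2+2s(1-n_2)$.

The third inequality is trivial if $\chi=1$. If $\chi=0$, both sides equal $6-2\operatorname{tr}F$.

Adding multiples of these inequalities gives

$$
\chi+|G_0E|^2\le\epsilon^{-1}(a_1M_{12}+a_2M_{23}+2M_{123})+2M_{13},
$$

with bounded constants $a_1,a_2$. Replacing $G_0$ by $G$ costs at most $C\zeta$. A principal minor of $G$ containing the index $2$ is $\epsilon$ times that of $DU$, and $M_{13}(G)=M_{13}(DU)$.

The minors of $DU$ are divergences:

$$
M_{12}=\partial_2(U_2\partial_1U_1)-\partial_1(U_2\partial_2U_1),\qquad M_{123}=\operatorname{div}(U_2\,\nabla U_3\times\nabla U_1),
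$$

and similarly for $M_{23}$ and $M_{13}$. Therefore

$$
m\le\operatorname{div}(U_2T'+U_1T'')+C\zeta . \tag{5.8}
$$

Here $T'$ and $T''$ are linear combinations, with bounded constant coefficients, of entries of $Dv$ and of $\nabla U_3\times\nabla U_1$. Each entry of this cross product is a sum of products with one factor from $D_\perp v$. So (5.7) gives $|T'|+|T''|\le C|P|$.

Testing (5.8) with $\xi^2$, where $\xi$ is a cut-off function, and using Young's inequality, we obtain

$$
\int\xi^2m\le C\int|\nabla\xi|^2|U|^2+C\int\xi^2\zeta . \tag{5.9}
$$

**Step 2 – A small excess vanishes.** Consider any sequence of data with $\zeta_k\to0$ in $L^1_{\rm loc}$. We show that there is $\delta_*=\delta_*(L)$ such that

$$
\limsup_k\Phi_k(Q_r(z))\le\delta_*\quad\Longrightarrow\quad\Phi_k(Q_{r/2}(z))\to0 . \tag{5.10}
$$

By scaling, let $z=0$ and $r=1$. For $\rho\in[\frac12,1]$, put

$$
\phi(\rho):=\limsup_k\ \min_R\int_{Q_\rho}m_R\le8\delta_* .
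$$

Fix $\rho$ and omit the index $k$. Write $\Phi:=\Phi(Q_\rho)$, and let $\bar F$ be the mean of $Du$ on $Q_\rho$. If $\delta_*$ is small and $k$ is large, $\bar F$ is close to a rotation. Take its polar decomposition $\bar F=RS$. Then

$$
S^2-I=\big(Du^TDu-I\big)_{Q_\rho}-\big((Du-\bar F)^T(Du-\bar F)\big)_{Q_\rho} .
$$

The mean of $\chi+|(Du-\bar F)E|^2$ is at most $\Phi$. It follows that

$$
|(S-I)E|\le|(S^2-I)E|\le C\Phi+o(1).
$$

Hence this particular rotation $R$ satisfies $\int_{Q_\rho}m_R\le C\phi(\rho)+o(1)$.

For this $R$, the mean of $DU$ is $E(S-I)E$, which is symmetric. Choose $c$ so that $U$ has mean zero. By (5.7), (A4) and (A5),

$$
\|U\|_{L^1(Q_\rho)}\le C\phi(\rho)+o(1),\qquad\|U\|_{L^3(Q_\rho)}\le C\phi(\rho)^{1/2}+o(1).
$$

Now $\|U\|_{L^2}^2\le\|U\|_{L^1}^{1/2}\|U\|_{L^3}^{3/2}$. Inserting this into (5.9) gives

$$
\phi(\rho')\le C(\rho-\rho')^{-2}\phi(\rho)^{5/4}\qquad\text{for }\tfrac12\le\rho'<\rho\le1 .
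$$

Iterating as in Lemma 5.3 yields $\phi(\frac12)=0$ if $\delta_*$ is small. This proves (5.10).

**Step 3 – Passage to a limit.** Suppose that the proposition fails for some $\Lambda$. After translation and scaling, we obtain data with $\epsilon_k\to0$ that satisfy (5.4) at $x=0$ with $\eta=1/k$, and

$$
\delta_*/2\le\Phi_k(Q_1)\le\delta_* . \tag{5.11}
$$

By (5.10), there are rotations $R_k$ such that $m_k:=m_{R_k}$ tends to $0$ in $L^1(Q_{1/2})$. Comparison with (5.4) gives $|R_ke_2-b_k|^2\le C\Lambda\epsilon_k$. Hence $m_k$ is bounded in $L^1_{\rm loc}(\mathbb R^3)$.

Define $U^k$ using $R_k$, with mean zero on $Q_{1/2}$. By (5.7) and (A5), $U^k$ is bounded in $W^{1,1}_{\rm loc}\cap L^3_{\rm loc}$. Along a subsequence, $U^k\to U$ in $L^2_{\rm loc}$, $\chi_k\overset*\rightharpoonup\omega$, and the $\lambda_i$ converge. Moreover $U=0$ on $Q_{1/2}$.

The limit satisfies

$$
2\operatorname{sym}DU\le\omega\Sigma,\qquad|D_\perp v|\le C,\qquad\det(I+D_\perp v)=1+(\lambda_1\lambda_3-1)\,\omega . \tag{5.12}
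$$

Here $\Sigma=\operatorname{diag}(\lambda_1^2-1,-2,\lambda_3^2-1)$ is negative definite on $V=\operatorname{span}(e_1,e_2)$.

The first relation holds in the sense of distributions and follows from (5.6). The second follows from (5.7). For the third, note that before the limit

$$
\det(I+D_\perp v)=(\operatorname{cof}(R^TDu))_{22}=t\,n_2+O(Z),\qquad0\le1-n_2\le C(\epsilon m+Z),
$$

and use the weak continuity of this minor.

**Step 4 – Half-spaces.** *Let $(U,\omega)$ be any pair with $\omega\ge0$ that satisfies the first relation in (5.12) on $\mathbb R^3$, and let $U=0$ on $\{X\cdot\nu<0\}$. Then $\omega=0$ and $U=f\nu$ for a scalar function $f$. If all of (5.12) holds and $\nu$ is not parallel to $e_2$, then $U=0$.*

To see this, take a unit vector $\tau\in V$ orthogonal to $\nu$. For $e=\pm\tau+s\nu$ with $s>0$ small, we have $e\cdot\Sigma e\le0$, and so $\partial_e(U\cdot e)\le0$. As in Lemma 5.4, this gives $U\cdot e\le0$, then $U\cdot\tau=0$, and then $\omega=0$.

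Now $\operatorname{sym}DU\le0$. The same argument then applies to every $\tau\perp\nu$, and shows that $U=f\nu$.

Put $\nu_\perp:=(\nu_1,0,\nu_3)$. The last relation in (5.12) becomes $\nu_\perp\cdot\nabla f=0$. If $\nu_\perp\ne0$, every line with this direction meets the half-space. Hence $f=0$.

**Step 5 – The limit vanishes on a slab.** Let

$$
O_a:=\{(X_1^2+X_3^2)/a^2+16X_2^2<1\}.
$$

We have $U=0$ on $O_{1/4}$. Suppose that $U=0$ on $O_a$ for some $a\ge\frac14$. We show that $U$ vanishes near every $z\in\partial O_a$.

This is clear at the poles $\pm e_2/4$, which lie in $Q_{1/2}$. At any other point, the outer normal $\nu$ satisfies $\nu_\perp\ne0$.

Fix $e$ with $e\cdot\nu>0$. For small $r$, a translation by $-C_ere$ moves $Q_r(z)$ into $O_a$. By (5.12) we have $\partial_e(U\cdot e)\le C_e$, so that $U\cdot e\le C_er$ a.e. on $Q_r(z)$. Taking $e=\nu_\perp$ and using $|D_\perp v|\le C$ gives $|v|\le C_zr$ there. Taking $e=\pm e_2+N\nu_\perp$ with $N$ large then gives $|U_2|\le C_zr$.

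So the rescalings $r^{-1}U(z+r\,\cdot)$ are locally bounded as $r\to0$. Their symmetric gradients are bounded above, and hence are locally bounded as measures. By (A4), the rescalings are precompact in $L^1_{\rm loc}$, and thus in $L^2_{\rm loc}$.

Every limit satisfies (5.12) and vanishes on $\{X\cdot\nu<0\}$. By Step 4 it is zero. Thus $(|U|^2)_{Q_r(z)}=o(r^2)$.

By (5.9), $\limsup_k(m_k)_{Q_r(z)}\le\delta_*$ for some small $r$. By (5.10), there are rotations $R_k'$ with $m_{R_k'}\to0$ in $L^1(Q_{r/2}(z))$.

On a small cube compactly contained in $O_a\cap Q_{r/2}(z)$, inequality (5.9) also gives $m_k\to0$ in $L^1$. Hence $|(R_k-R_k')E_k|\to0$, and so $m_k\to0$ in $L^1(Q_{r/2}(z))$. By (5.7), $U$ is constant on $Q_{r/2}(z)$, and therefore zero.

We have shown that the set of $a\ge\frac14$ for which $U=0$ on $O_a$ is relatively open. It is also closed. Hence $U=0$ on the slab $\{|X_2|<\frac14\}$.

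**Step 6 – Conclusion.** Apply the first part of Step 4, with $\nu=\pm e_2$, to the restrictions of $(U,\omega)$ to $\{\pm X_2>0\}$, extended by zero. This gives $v\equiv0$ on $\mathbb R^3$.

Consequently $Dv^k$ and

$$
\nabla U^k_3\times\nabla U^k_1=\operatorname{curl}(U^k_3\nabla U^k_1)
$$

tend to zero in the sense of distributions. Both are bounded in $L^2_{\rm loc}$. So $T_k',T_k''\rightharpoonup0$ in $L^2_{\rm loc}$.

Since $U^k$ converges strongly in $L^2_{\rm loc}$, inequality (5.8) gives $m_k\to0$ in $L^1_{\rm loc}$. This contradicts (5.11). ∎

## A Auxiliary estimates

**(A1) One-well rigidity** [FJM02, CDM14]. Let $O$ be a ball or a cube, and $1<p<\infty$. Then

$$
\min_{R\in\mathrm{SO}(d)}\|Du-R\|_{L^p(O)}\le C(d,p)\,\|\operatorname{dist}(Du,\mathrm{SO}(d))\|_{L^p(O)} .
$$

**(A2) Lipschitz truncation** [FJM02, Prop. A.1]. Let $O$ be a ball or a cube, $1\le p<\infty$, $u\in W^{1,p}(O,\mathbb R^d)$ and $\lambda>0$. There is $u_\lambda$ with

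$$
|Du_\lambda|\le C\lambda,\qquad\int_O|Du-Du_\lambda|^p\le C\int_{\{|Du|>\lambda\}}|Du|^p .
$$

The same holds for periodic maps, with means in place of integrals and with $C$ independent of the lattice. One extends $u$ from the periodic set where the maximal function of $|Du|$ is at most $2\lambda$.

**(A3) Maximal inequality.** Let $\mathcal M$ be the centred maximal operator over balls, or over boxes of one fixed shape. Then $|\{\mathcal Mf>t\}|\le C(d)\|f\|_{L^1}/t$. For periodic $f$, the volume fraction of $\{\mathcal Mf>t\}$ is at most $C(d)\langle|f|\rangle/t$.

**(A4) Bounded deformation** [Tem85]. On a cube $Q$, the space $BD(Q)$ embeds compactly into $L^1(Q)$. For each $U$ there is an infinitesimal rigid motion $\ell$ with

$$
\|U-\ell\|_{L^1(Q)}+\|U-\ell\|_{L^1(\partial Q)}\le C\|\operatorname{sym}DU\|_{L^1(Q)} .
$$

If $U$ has mean zero and $(DU)_Q$ is symmetric, the left-hand side controls $\ell$, by the divergence theorem. In that case $\|U\|_{L^1(Q)}\le C\|\operatorname{sym}DU\|_{L^1(Q)}$.

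**(A5) Anisotropic Sobolev inequality** [Tro69]. On a cube $Q\subset\mathbb R^3$,

$$
\|f-(f)_Q\|_{L^3(Q)}\le C\big(\|\partial_1f\|_{L^2(Q)}+\|\partial_2f\|_{L^1(Q)}+\|\partial_3f\|_{L^2(Q)}\big).
$$

The cited inequality is for compactly supported functions. Reflection and a cut-off give the version above with an extra term $\|f-(f)_Q\|_{L^2}$. This term is absorbed by interpolation between $L^1$ and $L^3$ and Poincaré's inequality.

In (A4) and (A5) the constants are uniform for side lengths in $[1,2]$.

**Lemma A.1 (From cubes to John domains).** *Let $\Omega$ be a John domain, $1\le p<\infty$ and $g\in L^p(\Omega)$. Suppose that for every cube $Q\Subset\Omega$ there is a constant $f_Q$ with $\|f-f_Q\|_{L^p(Q)}\le\|g\|_{L^p(Q)}$. Then for some cube $Q_0$,*

$$
\|f-f_{Q_0}\|_{L^p(\Omega)}\le C(d,p,J)\,\|g\|_{L^p(\Omega)} .
$$

*Proof.* This is the standard chain argument, see [Boj88]. A John domain is covered by cubes $Q\Subset\Omega$ with overlap at most $N=N(d,J)$, with the following property. Each cube $Q$ is joined to a fixed cube $Q_0$ by a chain of distinct cubes $Q_i$ of the cover, such that

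$$
Q\subset NQ_i,\qquad|Q_i\cap Q_{i+1}|\ge N^{-1}\max\{|Q_i|,|Q_{i+1}|\}.
$$

Put $a_P:=(|g|^p)_P^{1/p}$. Then $|f_{Q_i}-f_{Q_{i+1}}|\le C(a_{Q_i}+a_{Q_{i+1}})$, and hence

$$
|f_Q-f_{Q_0}|\,\mathbf 1_Q\le C\sum_Pa_P\mathbf 1_{NP} .
$$

Finally,

$$
\Big\|\sum_Pa_P\mathbf 1_{NP}\Big\|_{L^p}\le C\Big\|\sum_Pa_P\mathbf 1_P\Big\|_{L^p}\le C\|g\|_{L^p} .
$$

The first inequality is immediate for $p=1$. For $p>1$ it follows by duality and the maximal theorem. ∎

## References

[BJ87] J. M. Ball and R. D. James: *Fine phase mixtures as minimizers of energy.* Arch. Ration. Mech. Anal. 100 (1987), 13–52.

[BJ15] J. M. Ball and R. D. James: *Incompatible sets of gradients and metastability.* Arch. Ration. Mech. Anal. 218 (2015), 1363–1416.

[Boj88] B. Bojarski: *Remarks on Sobolev imbedding inequalities.* Lecture Notes in Math. 1351, Springer, 1988, 52–68.

[Bor26] M. Borken: *A characterization of submanifolds of $\mathbb R^{m\times n}$ satisfying optimal rigidity estimates.* arXiv:2609.13218.

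[CDM14] S. Conti, G. Dolzmann and S. Müller: *Korn's second inequality and geometric rigidity with mixed growth conditions.* Calc. Var. Partial Differential Equations 50 (2014), 437–454.

[CM04] N. Chaudhuri and S. Müller: *Rigidity estimate for two incompatible wells.* Calc. Var. Partial Differential Equations 19 (2004), 379–390.

[DKMS00] G. Dolzmann, B. Kirchheim, S. Müller and V. Šverák: *The two-well problem in three dimensions.* Calc. Var. Partial Differential Equations 10 (2000), 21–40.

[DS06] C. De Lellis and L. Székelyhidi Jr.: *Simple proof of two-well rigidity.* C. R. Math. Acad. Sci. Paris 343 (2006), 367–370.

[Eri83] J. L. Ericksen: *Theory of stress-free joints.* J. Elasticity 13 (1983), 3–15.

[FJM02] G. Friesecke, R. D. James and S. Müller: *A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity.* Comm. Pure Appl. Math. 55 (2002), 1461–1506.

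[Jam86] R. D. James: *Stress-free joints and polycrystals.* In: The Breadth and Depth of Continuum Mechanics, Springer, 1986, 381–405.

[Kin88] D. Kinderlehrer: *Remarks about equilibrium configurations of crystals.* In: Material Instabilities in Continuum Mechanics, Oxford University Press, 1988, 217–241.

[Kir03] B. Kirchheim: *Rigidity and geometry of microstructures.* Lecture Note 16, MPI MIS Leipzig, 2003.

[Koh91] R. V. Kohn: *The relaxation of a double-well energy.* Contin. Mech. Thermodyn. 3 (1991), 193–236.

[Mat92] J. P. Matos: *Young measures and the absence of fine microstructures in a class of phase transitions.* European J. Appl. Math. 3 (1992), 31–54.

[Mül87] S. Müller: *Homogenization of nonconvex integral functionals and cellular elastic materials.* Arch. Ration. Mech. Anal. 99 (1987), 189–212.

[Mül99] S. Müller: *Variational models for microstructure and phase transitions.* Lecture Notes in Math. 1713, Springer, 1999, 85–210.

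[NR24] S. Neukamm and K. Richter: *Linearization and homogenization of nonlinear elasticity close to stress-free joints.* arXiv:2406.04831.

[Šve93] V. Šverák: *On the problem of two wells.* In: Microstructure and Phase Transition, IMA Vol. Math. Appl. 54, Springer, 1993, 183–189.

[Tem85] R. Temam: *Mathematical Problems in Plasticity.* Gauthier-Villars, 1985.

[Tro69] M. Troisi: *Teoremi di inclusione per spazi di Sobolev non isotropi.* Ricerche Mat. 18 (1969), 3–24.

[ZJM09] Z. Zhang, R. D. James and S. Müller: *Energy barriers and hysteresis in martensitic phase transformations.* Acta Mater. 57 (2009), 4332–4352.
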